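\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\calclayout

\title[A Killing--Cartan theorem in tensor categories]
{A Killing--Cartan theorem in symmetric tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textup{(\alph*)}}

\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\odd}{\overline{\mathbf 1}}
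\newcommand{\g}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\uEnd}{\underline{\operatorname{End}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\sVec}{\operatorname{sVec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\begin{abstract}
We prove a Killing--Cartan classification in symmetric tensor categories of
characteristic zero and arbitrary growth. A linearly reductive Lie algebra
with nondegenerate Killing form and trivial centroid is either invariantless,
or a twisted form of $\fsl(X)$, of $\fso(X)$, or of an exceptional Lie
(super)algebra. In particular, all graded Lie algebras of this kind, including
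the contragredient ones, are on this list. We also obtain the same list, in
categories that need not be semisimple, from the nonvanishing of the Cartan
powers of the adjoint representation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper asks whether a symmetric tensor category of characteristic zero
can contain simple Lie algebras, with nondegenerate Killing form, beyond the
classical and the exceptional ones.

For categories of moderate growth the answer is known. They fiber over
supervector spaces by Deligne's theorem \cite{De02}, so Kac's classification
\cite{Kac} applies. Without a growth condition there is no such fiber functor,
and new examples appear. For instance, the interpolation categories
$\Rep(GL_t)$ and $\Rep(O_t)$ of \cite{De07} contain Lie algebras $\fsl(X)$ and
$\fso(X)$ with $\dim X$ not an integer. The possibility of further families
was raised by Deligne \cite{De96} and Vogel \cite{Vogel}.

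A general theory of Lie algebras in symmetric tensor categories was recently
developed by Angiono, Czenky, Etingof, Ostrik, Plavnik, and Sanmarco
\cite{ACEOPS}. They call a Lie algebra \emph{strongly semisimple} if its
Killing form is nondegenerate, and prove that it is then a direct sum of
simple ideals and has only inner derivations. They also study graded and
contragredient Lie algebras as a source of simple ones. This leaves the
problem of determining the simple ideals. The results known to us in this
direction concern objects of a prescribed shape, such as Lie algebras of small
length in the Verlinde category \cite{Newton}, composition algebras \cite{ER},
and diagrammatic categories attached to cubic Jordan algebras \cite{Westbury}.

Our main result is a classification with no restriction on the size of the Lie
algebra or on the growth of the category. Let $\g$ be strongly semisimple and
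linearly reductive, with centroid $\one$. We prove that \emph{if
$\Hom(\one,\g)\neq0$, then $\g$ is a twisted form of $\fsl(X)$, of $\fso(X)$,
or of an exceptional Lie (super)algebra}; see Corollary~\ref{cor:main}, and
Theorem~\ref{thm:main} for weaker hypotheses. Symplectic Lie algebras are
included among the $\fso(X)$ by a change of parity. The condition
$\Hom(\one,\g)\ne0$ holds whenever $\g$ has a nontrivial grading.

Two intermediate results hold in every symmetric tensor category of
characteristic zero. The first gives the same conclusion for an absolutely
simple, strongly semisimple Lie algebra whose Cartan powers are all non-zero;
see Theorem~\ref{thm:extremal} and Corollary~\ref{cor:cartan-powers}. The
second, Theorem~\ref{thm:graded}, treats graded Lie algebras. Its key step is
that the Casimir tensor satisfies a quadratic equation on the symmetric square
of the top component.

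The closest classical results are Zelmanov's classification of simple Lie
algebras with a finite grading \cite{Zelmanov}, and the theory of Lie algebras
generated by extremal elements \cite{CSUW,DFGG}. They guided our strategy,
although we do not use them. To have elements at our disposal, we make a base
change after which the Nullstellensatz holds, following an idea of Deligne
\cite{De90} and of Burklund, Schlank, and Yuan \cite{BSY}. The price is that
objects lose finite length, and nilpotent operators can acquire non-zero
trace; compare \cite[\S5.8]{De07}. Thus neither Cartan subalgebras nor the
Jacobson--Morozov theorem are available. We produce extremal elements instead
from a formal power of a Jordan determinant, modeled on the first non-zero
point of the Wallach set \cite[Chapter~VII]{FK}. We also adapt a linear
dependence argument of Martindale \cite{Martindale}, and use the construction
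of graded Lie algebras from hermitian forms, see \cite{Allison}.

We do not settle the case of an arbitrary invariantless Lie algebra; see
Question~\ref{q:anisotropic}. Our proofs use characteristic zero in an
essential way.

\section{Lie algebras and their points}\label{sec:conventions}

Throughout, $\Bbbk$ is algebraically closed of characteristic zero, and $\C$
is a symmetric tensor category over $\Bbbk$ in the sense of \cite{ACEOPS}. In
particular, objects have finite length and Hom spaces are finite-dimensional.
We replace $\C$ by $\C\boxtimes\sVec$, which affects none of our hypotheses,
and denote the odd line by $\odd$.

\subsection{Schematic notation}
As in \cite[\S2.1]{ACEOPS}, formulas written with elements stand for
identities of morphisms. A polynomial identity stands for its polarization.
Hence the identities of ordinary Lie algebras, Jordan algebras, and Jordan
pairs hold schematically. A sum $\sum x_i\otimes x^i$ over dual bases denotes
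a coevaluation, and $P$ denotes the symmetry of a tensor square.

\subsection{Basic notions}
An object $X$ is \emph{purely even} if $\wedge^nX=0$ for some $n$, and
\emph{purely odd} if $S^nX=0$ for some $n$. It is \emph{constant} if it is a
finite direct sum of copies of $\one$ and $\odd$.

Let $\g\neq0$ be a strongly semisimple Lie algebra in $\C$. We write
$(\ ,\ )$ for its Killing form, and
$\Omega=\sum\ad x_i\otimes\ad x^i\in\End(\g\otimes\g)$ for the Casimir tensor.
Thus
\begin{equation}\label{eq:Omega}
(\Omega(x\otimes z),y\otimes w)=([[x,y],z],w).
\end{equation}

\begin{definition}
We say that $\g$ is
\begin{itemize}
\item \emph{central} if its centroid, that is, the commutant of $\ad\g$ in
$\uEnd(\g)=\g\otimes\g^*$, is $\one$;
\item \emph{absolutely simple} if $\ad\g$ generates the algebra $\uEnd(\g)$;
\item \emph{isotropic} if it has a non-zero purely even subobject.
\end{itemize}
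\end{definition}

Following \cite{ACEOPS}, we call $\g$ \emph{invariantless} if
$\Hom(\one,\g)=0$, and \emph{linearly reductive} if all $\g$-modules in $\C$
are completely reducible. A Lie algebra that is not invariantless is
isotropic.

\begin{definition}\label{def:standard}
We call $\g$ \emph{standard} if there is a non-zero commutative algebra
$R\in\C^{\mathrm{ind}}$ such that the Lie $R$-algebra $R\otimes\g$ is
isomorphic to one of the following:
\begin{enumerate}
\item $\fsl(X)$, for a dualizable $R$-module $X$;
\item $\fso(X)$, for a dualizable $R$-module $X$ with a nondegenerate
symmetric form;
\item $R\otimes\mathfrak s$, where $\mathfrak s$ is one of $G_2$, $F_4$,
$E_6$, $E_7$, $E_8$, $G(3)$, $F(4)$.
\end{enumerate}
We then say that $\g$ is a \emph{twisted form} of this algebra.
\end{definition}

A skew form on $X$ is a symmetric form on $X\otimes\odd$, so (b) includes the
symplectic Lie algebras.

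\begin{lemma}\label{lem:burnside}
If $\g$ is central and linearly reductive, then it is absolutely simple.
\end{lemma}

\begin{proof}
Let $M\subseteq\uEnd(\g)$ be the unital algebra generated by $\ad\g$, and let
$I\subseteq M$ be an ideal. By linear reductivity, $I$ is a direct summand of
$M$ as a left and as a right module. Hence $I$ is generated by a central
idempotent, which is $0$ or $1$ because $\g$ is central. The trace form on $M$
is non-zero, and its radical is an ideal, so it is nondegenerate.

Let $\sum u_i\otimes u^i\in M\otimes M$ be its inverse, and put
$E(w)=\sum u_iwu^i$ for $w\in\uEnd(\g)$. For $a\in M$ we have $aE(w)=E(w)a$
and $E(aw)=E(wa)$. Since $\g$ is central, the first identity shows that $E$
takes values in $\one$, and the second that $E$ is a multiple of the trace.
Thus $\sum u_i\otimes u^i$ is a non-zero multiple of the inverse of the trace
form of $\uEnd(\g)$. This forces $M=\uEnd(\g)$.
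\end{proof}

\subsection{A Nullstellensatz}

\begin{lemma}\label{lem:R}
There is a non-zero commutative algebra $R\in\C^{\mathrm{ind}}$ such that
every non-zero finitely presented commutative $R$-algebra admits an
$R$-algebra morphism to $R$.
\end{lemma}

\begin{proof}
Put $R_0=\one$. Given $R_i$, well-order the isomorphism classes of finitely
presented $R_i$-algebras. Run through them, tensoring the current algebra over
$R_i$ with the next one whenever the result is non-zero, and taking colimits
at limit stages. Call the result $R_{i+1}$, and set $R=\varinjlim R_i$.
Filtered colimits of non-zero algebras are non-zero, because $\one$ is
compact. A non-zero finitely presented $R$-algebra is defined over some $R_i$.
It was non-zero when its turn came, so it maps to $R$.
\end{proof}

Fix such an $R$. Let $\N$ be the rigid category of direct summands of the
$R$-modules $R\otimes X$, $X\in\C$. The functor $\C\to\N$ is faithful, and we
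denote an object and its image by the same letter. An \emph{even point} of
$X\in\N$ is a morphism $\one\to X$ in $\N$, and an \emph{odd point} is a
morphism $\odd\to X$. We write $X^{\ev}$ for the space of even points, and set
$K=\one^{\ev}$. We call $X\in\N$ \emph{infinite} if it is not constant.

\begin{lemma}\label{lem:points}
\begin{enumerate}
\item The algebra $R$ is simple, $K$ is an algebraically closed field, and
$\one$ has no non-zero odd points.
\item Let $X\in\N$, and let $I\subseteq S(X^*)$ be a finitely generated
homogeneous ideal. If all homogeneous components of $S(X^*)/I$ are non-zero,
then $I$ vanishes at a non-zero even point of $X$.
\item A non-zero morphism $X_1\otimes\cdots\otimes X_n\to Y$ in $\N$ is
non-zero on some tuple of points.
\item Finitely many linearly independent points of $X\in\N$ span a constant
direct summand. Objects of $\N$ are projective $R$-modules.
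\item If $X\in\N$ is infinite, then its spaces of even and of odd points are
both infinite-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $I$ is a proper finitely generated ideal, then $R/I$ maps to $R$, so
$I=0$. Hence $R$ is simple and $K$ is a field. Applying Lemma~\ref{lem:R} to
$R[t]/(q(t))$ shows that every nonconstant $q\in K[t]$ has a root. An odd
point of $\one$ generates an ideal of square zero, so it vanishes.

We will use the following observation. Let $A$ be a finitely presented graded
$R$-algebra, and let $u:\one\to A$ be homogeneous of positive degree and not
nilpotent. Then $A/(u-1)\neq0$, so some morphism $A\to R$ sends $u$ to $1$.

(b) Take $A=S(X^*)/I\otimes S(X)$, and let $u$ be the coevaluation. Its $n$-th
power corresponds to the projection $S^nX^*\to(S(X^*)/I)_n$, which is
non-zero.

(c) By duality and induction, it suffices to treat $\varphi:X\to Y$. The
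associated pairing $X\otimes Y^*\to\one$ is surjective by (a), so
$\varphi^{\otimes n}\neq0$ for all $n$. If $S^n\varphi=0$ and
$\wedge^n\varphi=0$, then every Schur functor of degree $n^2$ kills $\varphi$,
which is impossible. After tensoring with $\odd$ if necessary, we may
therefore assume that $S^n\varphi\neq0$ for all $n$. Now apply the observation
to the pairing, viewed as an element of $S(X^*\oplus Y)$.

(d) By (c), every non-zero morphism $X\to\one$ in $\N$ has a section. Dually,
every non-zero point splits off, and the first assertion follows by induction.
An epimorphism from an $R$-module onto $\one$ is non-zero on some
$R\otimes X$, so it splits. Thus $\one$ is projective, and so is every
dualizable module.

(e) Suppose that $X^{\ev}$ is finite-dimensional. Splitting it off leaves an
object $X'$ without even points. By (b), $S^nX'=0$ for some $n$, so $X'$ has
fewer than $n$ independent odd points. Splitting these off leaves an object
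without points, which is zero by (c). The other parity is symmetric.
\end{proof}

Suppose that $\g$ is absolutely simple. Since $R$ is simple, $R\otimes\g$ has
no ideals other than $0$ and itself. If $\g$ is constant in $\N$, it is
therefore a finite-dimensional simple Lie superalgebra over $K$ with
nondegenerate Killing form. By \cite[Theorem~1]{Kac}, such an algebra is
special linear, orthosymplectic, or one of those in
Definition~\ref{def:standard}(c). Hence $\g$ is standard. It remains to study
infinite $\g$.

\section{Short triples and spin factors}\label{sec:spin}

In this section we work in $\N$. The Lie algebra $\g$ is absolutely simple,
strongly semisimple, and infinite.

\subsection{Short triples}
A \emph{short triple} is an $\fsl_2$-triple $(e,h,f)$ in $\g^{\ev}$ with
$e\neq0$ and $(\ad e)^3=0$. The following is Morozov's lemma. We recall the
proof, since it needs no finiteness.

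\begin{lemma}\label{lem:morozov}
Let $e,y\in\g^{\ev}$ and $h=[e,y]$. Assume that $e\ne0$, $(\ad e)^3=0$, and
$[h,e]=2e$. Then there is a short triple $(e,h,f)$ with $f\in K[\ad h]\,y$ and
$(e,f)=(e,y)$.
\end{lemma}

\begin{proof}
Let $E,H,Y$ be the adjoint actions of $e,h,y$ on $\g^{\ev}$. The identity
$[Y,E^{j+1}]=-(j+1)(H-j)E^j$ shows that $H-j$ maps
$\ker E\cap\operatorname{im}E^j$ into $\ker E\cap\operatorname{im}E^{j+1}$.
Hence $H(H-1)(H-2)=0$ on $\ker E$, and $H+2$ has a polynomial inverse there.
Since $(H+2)y\in\ker E$, there is $w\in\ker E\cap K[H]y$ with $(H+2)w=(H+2)y$.
Take $f=y-w$. Finally, $2(e,f)=(h,h)=2(e,y)$.
\end{proof}

Fix a short triple. The algebra $U(\fsl_2)/(e^3)$ is finite-dimensional and
semisimple, so $\g$ is the direct sum of the eigenspaces $\g[i]$ of $\ad h$,
for $|i|\le2$. Set
\[
J:=\g[2]=(\ad e)^2\g,\qquad V:=\g[1].
\]
Then $\g[0]=\fm\oplus[f,J]$, where $\fm$ is the centralizer of the triple. For
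$a,b\in J$ and $x,y,z\in V$, put
\begin{gather*}
\bar x=[f,x],\qquad a\circ b=\tfrac12[[a,f],b],\qquad \tau(a)=(a,f),\qquad
a\cdot x=[a,\bar x],\\
\omega(x,y)=(\bar x,y),\qquad T(x,y,z)=[[\bar x,y],z].
\end{gather*}
As in the Tits--Kantor--Koecher construction, $J$ is a Jordan algebra with
unit $e$. The automorphism $\sigma=e^{\ad e}e^{-\ad f}e^{\ad e}$ satisfies
$\sigma x=-\bar x$, $\sigma\bar x=x$, and $\sigma a=\frac12[f,[f,a]]$.

\begin{lemma}\label{lem:identities}
\begin{enumerate}
\item The forms $\tau(a\circ b)$ and $\omega$ are nondegenerate, and
$\omega(a\cdot x,y)=\tau(a\circ[x,y])$. In particular, $\omega$ is skew and
$J$ acts by self-adjoint operators.
\item We have $e\cdot x=x$, $[[f,a],x]=-a\cdot x$, and
\[
a\cdot(b\cdot x)+b\cdot(a\cdot x)=2(a\circ b)\cdot x.
\]
\item We have
\begin{align}
T(x,y,z)-T(x,z,y)&=-[y,z]\cdot x,\label{eq:T1}\\
T(x,y,z)-T(y,x,z)&=-[x,y]\cdot z.\label{eq:T2}
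\end{align}
\item Either $V=0$ and $\g[\pm2]$ generate $\g$, or $V$ is infinite and
$\g[\pm1]$ generate $\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Invariance gives $\tau(a\circ b)=-(a,\sigma b)$, and
$\omega(x,y)=-(\sigma x,y)$ by definition. Both forms are therefore
nondegenerate. Moreover, $\omega(x,y)=(f,[x,y])$ is skew, and
\[
\omega(y,a\cdot x)=(a,[\bar x,\bar y])=(a,\sigma[x,y])=-\tau(a\circ[x,y]).
\]

(b) The element $[a,f]$ sends $x$ to $a\cdot x$ and $\bar x$ to
$-\overline{a\cdot x}$. Apply it to $[b,\bar x]$.

(c) The first identity is the Jacobi identity. The second follows from
$[\bar x,y]-[\bar y,x]=[f,[x,y]]$ and (b).

(d) Let $Z=\g[-1]\oplus\g[1]$ if $V\neq0$, and $Z=\g[-2]\oplus\g[2]$
otherwise. Then $Z+[Z,Z]$ is a non-zero ideal, so it equals $\g$. If $Z$ were
constant, then $\g$ would be a summand of a constant object.
\end{proof}

The next lemma will identify $\g$ with a classical Lie algebra.

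\begin{lemma}\label{lem:recognition}
Let $\fu$ be $\fsl(X)$ or $\fso(X)$, with $X\in\N$. Suppose that $\fu$ and
$\g$ have inner gradings supported in degrees $-2,\ldots,2$, and are generated
in degrees $\pm1$. If there are isomorphisms $\fu_{\pm1}\cong\g_{\pm1}$
preserving the triple brackets $[[\fu_{-1},\fu_1],\fu_{\pm1}]$, then
$\fu\cong\g$.
\end{lemma}

\begin{proof}
Let $\mathfrak d\subseteq\fu\oplus\g$ be the subalgebra generated by the two
graphs. By the hypothesis and the Jacobi identity, $\mathfrak d_{\pm1}$ are
exactly the graphs. The kernel of $\mathfrak d\to\fu$ is thus a proper ideal
of $\g$, so it is zero. We obtain an epimorphism $\fu\to\g$. Its kernel lies
in even degrees, hence commutes with $\fu_{\pm1}$ and is central.

Consequently, the Killing form of $\fu$ is the pullback of that of $\g$. For
$\fsl(X)$ it equals $2\dim(X)\tr(xy)$, so $\dim X\neq0$. In both cases the
trace form of $X$ is then nondegenerate on $\fu$. Since $\fu$ is perfect, its
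center is zero.
\end{proof}

\subsection{Spin factors}
We say that $J$ is a \emph{spin factor} if $J=\one e\oplus W$, where
$W=\ker\tau$ and $W\circ W\subseteq\one e$. Then $w\circ w'=Q(w,w')e$ for a
nondegenerate symmetric form $Q$ on $W$. By Lemma~\ref{lem:identities}(b), $V$
is a module over the Clifford algebra of $W$.

\begin{proposition}\label{prop:weyl}
If $J$ is a spin factor and $V\neq0$, then $W\cong\one^{\oplus d}$ for some
$d\geq0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:points}(e), it suffices to show that $W$ has no non-zero odd
point. Suppose that $u$ is one, and choose an odd point $v$ with
$Q(u,v)\neq0$. As operators on $V$, they satisfy $uv-vu\in K^\times$. The Weyl
algebra is simple, so the powers of $u$ are linearly independent points of
$\uEnd(V)$.

The even point $\xi=\frac12[[f,u],[f,u]]$ acts on $V$ by $u^2$. It acts on $J$
by a non-zero multiple of $a\mapsto\tau(u\circ a)u$, an operator of square
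zero. In particular, it kills $e$, so $\xi\in\fm$. We have
$[\xi,\fm]\subseteq[[f,J],[f,J]]$, and $\xi$ acts on $[f,J]$ and on
$[[f,J],[f,J]]$ through $J$ and $J\otimes J$. Hence $(\ad\xi)^4=0$ on $\g[0]$.

For a trilinear map of $(x,y,z)\in V^3$, let $D_1,D_2,D_3$ be the commuting
operations of applying $\ad\xi$ to $x,y,z$, respectively. Then $(D_1+D_2)^4$
kills $T(x,y,z)$, and $(D_1+D_3)^4$ kills $T(x,z,y)$. By \eqref{eq:T1}, their
product kills
\[
F(x,y,z):=[y,z]\cdot x.
\]
Also $(D_2+D_3)^2F=0$. It follows that $(D_1^2-D_2^2)^NF=0$ for some $N$.

By Lemma~\ref{lem:identities}(a), the map $(D_2+D_3)F$ is a non-zero multiple
of $\omega(u\cdot y,z)\,u\cdot x$. Applying $(D_1^2-D_2^2)^N$ to it, and using
that $\omega$ is nondegenerate, we obtain
\[
\sum_{i=0}^N(-1)^i\binom Ni\,u^{4i+1}\otimes u^{4(N-i)+1}=0
\quad\text{in }\uEnd(V)\otimes\uEnd(V).
\]
This contradicts the linear independence of the powers of $u$, by
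Lemma~\ref{lem:points}(d).
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:spin}
Suppose that $\g$ has a short triple for which $J$ is a spin factor, with $W$
isomorphic to neither $0$ nor $\one$. Then $\g$ is isomorphic to $\fsl(X)$ or
$\fso(X)$ for some $X\in\N$.
\end{theorem}

\begin{proof}
Assume first that $V=0$. The triple brackets of $\g[\pm2]$ are determined by
$J$, through the automorphism $\sigma$ and the usual formula
\[
[[a,\sigma b],c]=-2\bigl((a\circ b)\circ c+a\circ(b\circ c)-b\circ(a\circ c)\bigr).
\]
The subalgebra $\fso_3\subseteq\fso(W\oplus\one^{\oplus3})$ gives a short
triple with an isomorphic Jordan algebra. After halving degrees,
Lemma~\ref{lem:recognition} yields $\g\cong\fso(W\oplus\one^{\oplus3})$.

Assume from now on that $V\neq0$. Then $V$ is infinite, and
$W\cong\one^{\oplus d}$ with $d\geq2$. Let $A$ be the image of the Clifford
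algebra of $W$ in $\End_{\N}(V)$, which we also regard as a constant object.
It is a product of one or two matrix algebras of size at least $2$, and $J$
embeds in each factor. Taking adjoints with respect to $\omega$ defines an
involution $*$ of $A$. Both $\fm$ and $[f,J]$ normalize $A$, and hence so does
$\g[0]$.

\smallskip
\noindent\emph{Step 1. No non-zero element of $A$ factors through a constant
object.}
This is clear if $A$ is simple. Otherwise, the central idempotents give a
$\g[0]$-stable decomposition $V=V_+\oplus V_-$. Suppose that they are
self-adjoint. For $x\in V_+$ and $y\in V_-$, the element $[\bar x,y]$ is then
orthogonal to $\g[0]$, so it is zero. By \eqref{eq:T1}, $[V_-,V_-]$ kills
$V_+$. Thus $[V_-,V_-]=0$ and $\omega$ vanishes on $V_-$, a contradiction.
Hence $*$ exchanges the two factors. It follows that $V_-\cong V_+^*$, so both
summands are infinite, and the claim follows.

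\smallskip
\noindent\emph{Step 2. The triple bracket comes from a hermitian form.}
Call a trilinear map on $V$ \emph{elementary} if it has the form
\[
h_1(y,z)x+h_2(x,z)y+h_3(x,y)z,\qquad h_i:V\otimes V\to A.
\]
The $h_i$ are unique. Indeed, if this map is zero and $y,z$ are points, then
$h_1(y,z)$ factors through a constant object. So $h_1=0$ by Step~1 and
Lemma~\ref{lem:points}(c), and similarly $h_2=h_3=0$.

Since $\g[0]$ normalizes $A$, for each $a\in A$ there is
$h_a:V\otimes V\to A$ with
\begin{equation}\label{eq:T3}
T(x,y,az)-aT(x,y,z)=h_a(x,y)z.
\end{equation}
Modulo elementary maps, $T$ is symmetric by \eqref{eq:T1} and \eqref{eq:T2}.
By \eqref{eq:T3}, the map $T(x,ay,bz)$ is therefore congruent to both $abT$
and $baT$. The commutators generate $A$ as a left ideal, so $T$ is elementary.

Comparing terms in \eqref{eq:T1}, \eqref{eq:T2}, and \eqref{eq:T3}, we find
that the three coefficients of $T$ are the same map $\langle\ ,\ \rangle$, and
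that
\begin{gather}
T(x,y,z)=\langle y,z\rangle x+\langle x,z\rangle y+\langle x,y\rangle z,
\label{eq:T-hermitian}\\
\langle y,x\rangle-\langle x,y\rangle=[x,y],\qquad
\langle x,ay\rangle=a\langle x,y\rangle.\label{eq:hermitian}
\end{gather}
The element $[\bar x,y]+[\bar y,x]$ lies in $\fm$, so it is skew for $\omega$.
For points $x,y$, it acts by $\langle x,y\rangle+\langle y,x\rangle$ plus an
operator factoring through a constant object. By Step~1,
$\langle x,y\rangle+\langle y,x\rangle$ is skew. Since $[x,y]$ is
self-adjoint, we get $\langle x,y\rangle^*=-\langle y,x\rangle$. Thus
$\langle\ ,\ \rangle$ is a skew-hermitian form. It is nondegenerate, because
$\omega$ is its composite with a linear function on $A$, by
\eqref{eq:hermitian}.

\smallskip
\noindent\emph{Step 3. The model.}
Add a hyperbolic plane, $\widetilde V=V\oplus Aw_+\oplus Aw_-$, with
$\langle w_-,w_+\rangle=1$ and $\deg w_\pm=\pm1$. By Morita equivalence, the
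$A$-linear skew endomorphisms of $\widetilde V$ form a Lie algebra $\fso(X)$
if $A$ is simple, and $\mathfrak{gl}(X)$ otherwise. The components of degree
$\pm1$ are off-diagonal blocks, and they generate $\fu=\fso(X)$ or
$\fu=\fsl(X)$, respectively.

Put $s(v,w)=\langle v,\cdot\,\rangle w+\langle w,\cdot\,\rangle v$. Then
$s(av,w)=s(v,a^*w)$ and $\fu_{\pm1}=s(w_\pm,V)$. Using
$[\eta,s(v,w)]=s(\eta v,w)+s(v,\eta w)$, we compute
\begin{align*}
[s(w_-,x),s(w_+,y)]&=s(x,y)+s(w_+,\langle x,y\rangle w_-),\\
[[s(w_-,x),s(w_+,y)],s(w_+,z)]
&=s\bigl(w_+,\langle x,z\rangle y+\langle y,z\rangle x+\langle x,y\rangle z\bigr).
\end{align*}
By \eqref{eq:T-hermitian}, the maps $s(w_+,x)\mapsto x$ and
$s(w_-,x)\mapsto\bar x$ preserve one triple bracket. They preserve the other
as well, since the isometry $w_+\mapsto-w_-$, $w_-\mapsto w_+$ corresponds to
$\sigma$. We conclude by Lemma~\ref{lem:recognition}.
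\end{proof}

\section{Extremal points}\label{sec:extremal}

In this section $\C$ is arbitrary, and $\g$ is absolutely simple and strongly
semisimple.

\begin{definition}
A non-zero $e\in\g^{\ev}$ is \emph{extremal} if
$\Omega(e\otimes e)=c\,e\otimes e$ for some $c\in K^\times$. By
\eqref{eq:Omega}, this means that $[[e,y],e]=c(e,y)e$ for $y\in\g$.
\end{definition}

Fix $c$, and let $\mathcal E$ be the set of extremal points with this
constant. It is stable under automorphisms of $\g$. It also contains the
leading coefficient of every polynomial curve in $\mathcal E$, since the
defining equation is homogeneous.

Let $e\in\mathcal E$. By Lemma~\ref{lem:points}(d), there is $y\in\g^{\ev}$
with $(e,y)=2/c$. Lemma~\ref{lem:morozov} then gives a short triple $(e,h,f)$
with $J=\one e$, $(e,f)=2/c$, and $f=-\sigma e\in\mathcal E$. We call it an
\emph{extremal triple}. If $e$ is a weight vector for a torus, we can choose
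$y$, and hence $f$, of the opposite weight. If $e$ centralizes another short
triple, we can choose $y$ and $f$ in the same centralizer.

\begin{lemma}\label{lem:commuting}
If $\g$ is infinite and $\mathcal E\neq\varnothing$, then $\g$ contains two
commuting extremal triples with the same constant $c$.
\end{lemma}

\begin{proof}
Fix an extremal triple $(e,h,f)$. By Lemma~\ref{lem:identities}(d), $V$ is
infinite. The map $x\mapsto(\ad x)^4f\in Ke$ is a quartic form on the
infinite-dimensional space $V^{\ev}$, so it vanishes at some $x\neq0$. Since
$[x,f]\neq0$, the leading coefficient of $e^{t\ad x}f$ is a multiple of
$(\ad x)^jf$ with $1\le j\le3$. It belongs to $\mathcal E$. If $j=2$, it lies
in $\fm$ and we are done.

Otherwise, applying $\sigma$ if $j=3$, we obtain an extremal triple
$(e',h',f')$ with $e'\in\g[-1]$ and $f'\in\g[1]$. Then $[e,f']=[f,e']=0$ and
$[h,e']=-e'$. Also $[h',e]=-e$, because
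\[
([h',e],f)=(h',h)=-(e',f')=-(e,f).
\]
The Serre relations follow from extremality. Thus the two triples generate a
copy of $\fsl_3$, all of whose root vectors are extremal.

The action of $U(\fsl_3)$ on $\g$ factors through a finite-dimensional
quotient. For each coroot, the eigenspace of eigenvalue $2$ is spanned by the
root vector. Hence the weights of $\g$ are $0$, the roots
$\varepsilon_i-\varepsilon_j$ with weight spaces $\one$, and the weights
$\pm\varepsilon_i$. The last six weight spaces are permuted by the Weyl group
and by duality. They are infinite, since $V$ is.

Let $v$ be a root vector of weight $\varepsilon_2-\varepsilon_1$. For an even
point $z\neq0$ of weight $\varepsilon_1$, the elements $(\ad z)^jv$, for
$j=1,2,3$, have weights $\varepsilon_2$, $-\varepsilon_3$,
$\varepsilon_1-\varepsilon_3$. The first is non-zero. The third is given by a
cubic form in $z$, so we can choose $z$ to make it vanish. The leading
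coefficient of $e^{t\ad z}v$ is then an element of $\mathcal E$ of some weight
$\mu=\pm\varepsilon_i$. If $\alpha$ is a root orthogonal to $\mu$, then
$\mu\pm\alpha$ are not weights. So the extremal triples of weights $\mu$ and
$\alpha$ commute.
\end{proof}

\begin{theorem}\label{thm:extremal}
An absolutely simple, strongly semisimple Lie algebra with an extremal point
is standard.
\end{theorem}

\begin{proof}
We may assume that $\g$ is infinite. Let $(e_i,h_i,f_i)$, $i=1,2$, be as in
Lemma~\ref{lem:commuting}, and let $\g[i,j]$ be the joint eigenspaces of $h_1$
and $h_2$. Since the $2$-eigenspace of $h_i$ is $\one e_i$, we have
$\g[i,j]=0$ for $|i|+|j|>2$. Hence the sum $(e,h,f)$ of the two triples is
short, and
\[
J=\one e_1\oplus\g[1,1]\oplus\one e_2.
\]
If $\g[1,1]=0$, then $h_2$ kills the $\pm1$-eigenspaces of $h_1$. These
generate $\g$, so this is impossible.

Let $w\in\g[1,1]$. Pairing with $f_1$ and $f_2$ shows that both coefficients
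of $w\circ w\in\one e_1\oplus\one e_2$ equal $\frac c4([w,f_1],[w,f_2])$.
Moreover, $(e_1-e_2)\circ w=0$ and $(e_1-e_2)\circ(e_1-e_2)=e$. Thus $J$ is a
spin factor with $W=\one(e_1-e_2)\oplus\g[1,1]$, and Theorem~\ref{thm:spin}
applies.
\end{proof}

The hypothesis can be tested in $\C$. For $c\in\Bbbk$ and $n\geq2$, define the
\emph{Cartan power}
\[
Y_n(c):=S^n\g\cap\ker(\Omega_{12}-c)\subseteq\g^{\otimes n}.
\]

\begin{corollary}\label{cor:cartan-powers}
Let $\g$ be absolutely simple and strongly semisimple. If there is $c\neq0$
such that $Y_n(c)\neq0$ for all $n$, then $\g$ is standard.
\end{corollary}

\begin{proof}
Let $I\subseteq S(\g^*)$ be the ideal of the equation
$\Omega(x\otimes x)=c\,x\otimes x$. The component of degree $n$ of $S(\g^*)/I$
is $Y_n(c)^*$. So Lemma~\ref{lem:points}(b) provides an extremal point.
\end{proof}

\section{Graded Lie algebras}\label{sec:graded}

Let $\g=\bigoplus_{|i|\le m}\g_i$ be an absolutely simple, strongly semisimple
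graded Lie algebra in $\C$, with $m>0$ and top component $B:=\g_m\neq0$. We
identify $\g_{-m}$ with $B^*$. Then $(B,B^*)$ is a Jordan pair, with
$Q_xy=\frac12[[x,y],x]$. By absolute simplicity and the PBW decomposition,
$\g_0$ generates the algebra $\uEnd(B)$.

Let $\sum\xi_k\otimes\xi^k$ be the inverse of the restriction of the Killing
form to $\g_0$, and let $\theta$ be its action on $B\otimes B$. Since positive
degrees kill $B$, this is the restriction of $\Omega$. From \eqref{eq:Omega}
and $[B,B]=0$, we get
\begin{equation}\label{eq:theta}
\theta=\theta P=P\theta,\qquad
(Q_xy,y')=\tfrac12(\theta(x\otimes x),y\otimes y').
\end{equation}
The element $\sum\xi_k\xi^k$ acts on $B$ by a scalar $p$. By \eqref{eq:theta},
the partial trace of $\theta$ is also $p$.

\subsection{The Casimir tensor on the top component}

\begin{lemma}\label{lem:theta-nonzero}
If $\C$ is semisimple and $S^2B\neq0$, then $\theta\neq0$.
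\end{lemma}

\begin{proof}
Suppose that $\theta=0$, and put $A(x,y)=\ad x\ad y$ for $x\in B$ and
$y\in B^*$. We have $\ad x\ad x'=0$ and $\ad y\ad y'=0$. Expanding
$\ad[x,[x',y]]=0$ and $\ad[y,[y',x]]=0$ shows that $A(x,y)A(x',y')$ is skew in
$x,x'$ and skew in $y,y'$. Hence the $A(x,y)$ generate a commutative unital
algebra. For $u$ in this algebra and $\xi\in\g_0$,
\[
\tr\bigl([\ad\xi,A(x,y)]\,u\bigr)=\tr\bigl(\ad\xi\,[A(x,y),u]\bigr)=0.
\]
Thus $\tr(A(x,y)A(x',y')u)$ is $\g_0$-invariant in $(x,y)$ and in $(x',y')$
separately. Since $\g_0$ generates $\uEnd(B)$, it has the form
$(x,y)(x',y')\lambda(u)$. It is also skew in $x,x'$, and $S^2B\neq0$, so it
vanishes.

As $\C$ is semisimple, there is $\varphi\in\End_\C(B)$ with $\tr\varphi\neq0$.
Contracting $A$ with $\varphi$ gives $A_\varphi\in\End_\C(\g)$ with
$\tr A_\varphi=\tr\varphi$ and $\tr A_\varphi^j=0$ for $j\geq2$. But
$\End_\C(\g)$ is finite-dimensional, so $A_\varphi$ is the sum of a nilpotent
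endomorphism and a linear combination of these higher powers. Therefore
$\tr A_\varphi=0$, a contradiction.
\end{proof}

We call an algebra in $\C$ \emph{semiprime} if it has no non-zero nilpotent
ideals. For the rest of this section we assume that
\begin{equation}\label{eq:assumption}
\theta\neq0,\quad\text{and the image of $U(\g_0)$ in $\uEnd(B\otimes B)$ is
semiprime.}
\end{equation}
Let $\kappa=\sum\ad\xi_k\ad\xi^k\in\End_\C(\g_0)$. Every $z\in\Bbbk[\kappa]$
is self-adjoint and satisfies $z[\xi,\eta]=[z\xi,\eta]$. Let $\theta_z$ be the
action of $\sum z\xi_k\otimes\xi^k$ on $B\otimes B$.

\begin{lemma}\label{lem:theta-z}
\begin{enumerate}
\item On $S^2B$ we have $\theta^2=p\theta-\theta_\kappa$.
\item Every $\theta_z$ is diagonalizable.
\item If $z$ is nilpotent, then $\theta_z$ is a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\eta\in\g_0$, we have $\sum\xi_k\eta\xi^k=p\eta-\frac12\kappa(\eta)$
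on $B$. Using $\theta(1\otimes\xi)=\theta(\xi\otimes1)P$, we obtain
\[
0=\sum(\xi_k\otimes1)[\xi^k\otimes1+1\otimes\xi^k,\theta]
=(p+\theta)\theta-\bigl(p\theta-\tfrac12\theta_\kappa\bigr)(1+P).
\]

(b) The central element $\sum z(\xi_k)\xi^k$ of $U(\g_0)$ acts on $B\otimes B$
by $2\theta_z$ plus a scalar. Its nilpotent part generates a nilpotent ideal
in the image of $U(\g_0)$, so it is zero.

(c) Let $\mathfrak a=[B,B^*]$, an ideal of $\g_0$, and let $L_j$ be the image
of $z^j\mathfrak a$ in $\uEnd(B)$. Contracting one factor of $\theta_{z^j}$
with $x\otimes y\in B\otimes B^*$ gives the action of $z^j[x,y]$. Hence
$\theta_{z^j}\in L_j\otimes L_j$, and $\theta_{z^j}$ is a scalar if and only
if $L_j\subseteq\one$.

Suppose that $j\geq1$ is maximal such that $\theta_{z^j}$ is not a scalar.
Then $[z^j\mathfrak a,z^j\mathfrak a]=[z^{2j}\mathfrak a,\mathfrak a]$ acts on
$B$ by zero. So $L_j$ generates a commutative algebra $L$, which is normalized
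by $\g_0$. The spectral idempotents of $\theta_{z^j}$ lie in $L\otimes L$.
Derivations of a commutative algebra kill idempotents, so these idempotents
commute with $\g_0\otimes1$ and $1\otimes\g_0$. They are therefore scalars,
which contradicts (b).
\end{proof}

\begin{lemma}\label{lem:two-factors}
Suppose that $\uEnd(B)$ is generated by commuting unital subalgebras
$A_1,A_2\neq\one$, and that $\theta=\theta'+\theta''$ with symmetric tensors
$\theta'\in A_1\otimes A_1$ and $\theta''\in A_2\otimes A_2$. Then $\theta^2$
is a scalar on $S^2B$.
\end{lemma}

\begin{proof}
Write $A_i\otimes A_i=S_i\oplus N_i$ for the decomposition into symmetric and
skew tensors. Then $N_i\neq0$, and $P$ commutes with $S_i$ and anticommutes
with $N_i$. The product $N_i\cdot\uEnd(B\otimes B)$ is a non-zero two-sided
ideal, so it is the whole algebra. In particular, $wN_i=0$ implies $w=0$.

The element $\theta'(1-P)=-\theta''(1-P)$ commutes with $S_1$. Hence, for
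$u\in S_1$, the commutator $w=[u,\theta']$ satisfies $w=wP$. Now $w$ commutes
with $N_2$ and $wP$ anticommutes with it, so $w=0$. Thus $\theta'$ is central
in $S_1$.

For $d\in N_1$, put $\psi(d)=\theta'd+d\theta'\in N_1$. Then
$\psi(d)d'=d\psi(d')$ and $\psi(ud)=u\psi(d)$, for $d'\in N_1$ and $u\in S_1$.
Therefore
\[
\psi(d)\,w\,d'=d\,w\,\psi(d')
\]
for $w\in S_1$ and for $w\in N_1$, and hence for all $w\in\uEnd(B\otimes B)$.
This says that $\psi\otimes1=1\otimes\psi$ on $N_1\otimes N_1$, so $\psi$ is a
scalar. Consequently, $G_1=\theta'-\psi/2$ commutes with $S_1$ and
anticommutes with $N_1$. Its square commutes with $A_1\otimes A_1$ and
$A_2\otimes A_2$, so it is a scalar.

Define $G_2$ from $\theta''$ in the same way, so that $\theta=G_1+G_2+\gamma$
for a scalar $\gamma$. In the equation $\theta=\theta P$, every term commutes
or anticommutes with each of $N_1$ and $N_2$. Since $wN_i=0$ implies $w=0$, we
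may separate the terms according to these two signs. This gives $\gamma=0$ and
$G_2=G_1P$. Hence $\theta=2G_1$ on $S^2B$.
\end{proof}

\begin{proposition}\label{prop:quadratic}
There are scalars $c\neq0$ and $c'$ such that $(\theta-c)(\theta-c')=0$ on
$S^2B$. They can be chosen so that either $c'\neq0$ or $p\in\{0,c\}$.
\end{proposition}

\begin{proof}
The operator $\theta$ is diagonalizable and non-zero on $S^2B$. If it is a
scalar $c$ there, take $c'=c$. Assume that it is not.

The generalized eigenspaces of $\kappa$ are orthogonal commuting ideals of
$\g_0$. Let $z_i\in\Bbbk[\kappa]$ be the projections onto them, so that
$\theta=\sum\theta_{z_i}$. If two of the $\theta_{z_i}$ are not scalars, apply
Lemma~\ref{lem:two-factors} to the algebras generated by one of these two
ideals and by all the other ideals. We get the assertion with $c'=-c$.

Otherwise, Lemma~\ref{lem:theta-z}(c) gives $\theta_\kappa=\alpha\theta+\beta$
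for some scalars $\alpha,\beta$. By Lemma~\ref{lem:theta-z}(a), the minimal
polynomial of $\theta$ on $S^2B$ is $t^2-(p-\alpha)t+\beta$. Its roots are
distinct. If $\beta\neq0$, both are non-zero. If $\beta=0$, they are
$c=p-\alpha$ and $c'=0$. The partial trace of $\theta_\kappa$ is zero, because
$\kappa$ kills the central element $\sum\xi_k\tr_B(\xi^k)$. So in this case
$\alpha p=0$, that is, $p\in\{0,c\}$.
\end{proof}

\subsection{The existence of extremal points}

\begin{theorem}\label{thm:graded}
Let $\g$ be an absolutely simple, strongly semisimple, nontrivially graded Lie
algebra satisfying \eqref{eq:assumption}. If its top component $B$ is not
purely odd, then $\g$ is standard.
\end{theorem}

\begin{proof}
We may assume that $\g$ is infinite. Let $c,c'$ be as in
Proposition~\ref{prop:quadratic}. By Corollary~\ref{cor:cartan-powers}, we may
also assume that $Y_n(c)=0$ for some $n$, and hence for all large $n$.

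For $y\in B^*$, the product $a\circ b=\frac12[[a,y],b]$ makes $B$ a Jordan
algebra, with quadratic operators $U_a=Q_aQ_y$. Let $x^j$ be the powers of
$x\in B$ in this algebra. We regard the quasi-inverse $z=\sum_{j\geq1}x^j$ as
a formal power series in $y$. The addition formula for quasi-inverses
\cite[\S3]{Loos} gives $\partial_vz=Q_zv$ for $v\in B^*$. Since $(Q_zv,v')$ is
symmetric, the one-form $v\mapsto(z,v)$ is closed. Its primitive is
\[
\ell(y)=\sum_{j\geq1}\frac{(x^j,y)}{j}.
\]
Put $s=-c'/2$ and $G=(e^{s\ell}-1)/s$, with $G=\ell$ if $s=0$. The gradient of
$G$ is $e^{s\ell}z$. By \eqref{eq:theta}, its Hessian is
\[
\tfrac12e^{s\ell}(\theta-c')(z\otimes z),
\]
which is killed by $\theta-c$. So for $n\ge2$ the component of $G$ of degree
$n$, viewed as an element of $S^nB$, lies in $Y_n(c)$. We conclude that
\begin{equation}\label{eq:polynomial}
e^{s\ell}\ \text{ and }\ e^{s\ell}z\ \text{ are polynomials in $y$ of bounded
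degree.}
\end{equation}

Suppose that $c'=0$. Then $x^n=0$ identically in $x,y$ for some $n$. Take $n$
minimal; we have $n\geq3$ because $\theta\neq0$. By \eqref{eq:theta},
multiplication by $a$ has trace $\frac p2(a,y)$, and
\[
\tr U_a=\tfrac14(\theta^2(a\otimes a),y\otimes y)=\tfrac c2(a^2,y).
\]
The derivative of $x^n$ with respect to $x$ is $\sum_{i+j=n-1}U_{x^i,x^j}$.
Here $U_{a,b}$ is the polarization with $U_{a,a}=U_a$, and $U_{x^0,a}$ is
multiplication by $a$. Taking the trace, we get
\[
\bigl(p+\tfrac{n-2}2\,c\bigr)(x^{n-1},y)=0.
\]
Since $p\in\{0,c\}$, it follows that $(x^{n-1},y)=0$. Its gradient in $y$ is
$(n-1)x^{n-1}$, so $x^{n-1}=0$, contradicting minimality. Therefore $s\neq0$.

We now take even points $x,y$ and restrict to the line $ty$. By
\eqref{eq:polynomial},
\[
F(t)=\exp\Bigl(s\sum_{j\ge1}(x^j,y)\frac{t^j}j\Bigr)
\qquad\text{and}\qquad F(t)\sum_{j\geq1}x^jt^{j-1}
\]
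are polynomials in $t$. This has three consequences.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The element $x$ is algebraic over $K$.
\item If $x$ is nilpotent, then $(x,y)=0$. Indeed, $F'/F$ is then a
polynomial, so $F=1$.
\item If $x$ is idempotent, then $r(x,y):=-s(x,y)$ is a nonnegative integer,
since $F=(1-t)^{r(x,y)}$.
\end{enumerate}
As $B$ is not purely odd, it has a non-zero even point $x$, and we can choose
$y$ with $(x,y)\neq0$. By (i) and (ii), there is a non-zero idempotent $e$ in
$B^{\ev}$ for this $y$.

Any such pair $(e,y)$ gives, by Lemma~\ref{lem:morozov}, a short triple
$(e,h,f)$ with $f\in B^*$ and $r(e,f)=r(e,y)$. Its Jordan algebra $J$ is
contained in $B$, so (i)--(iii) apply to $J^{\ev}$ with $y=f$. Every element
of $J^{\ev}$ is thus a linear combination of idempotents plus a nilpotent
element, and $\tau$ kills nilpotent elements. For an idempotent
$e'\in J^{\ev}$, we have
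\[
r(e',f)+r(e-e',f)=r(e,f).
\]
If $r(e,f)=0$, then (iii) forces $\tau=0$ on $J^{\ev}$. This is impossible,
since $\tau(a\circ b)$ is nondegenerate on $J^{\ev}$ by
Lemmas~\ref{lem:identities}(a) and~\ref{lem:points}(d). So $r$ is positive for
every non-zero idempotent.

Choose $(e,y)$ with $r(e,y)$ minimal. Then $J^{\ev}$ has no idempotents other
than $0$ and $e$. Hence $\ker\tau\subseteq J^{\ev}$ consists of nilpotent
elements, and $\tau(a\circ a)=0$ on it. By nondegeneracy, $J^{\ev}=Ke$.
Lemma~\ref{lem:points} now gives $J=\one e\oplus W$ with
$W\cong\odd^{\oplus d}$. If $d=0$, then $e$ is extremal and
Theorem~\ref{thm:extremal} applies. If $d>0$, then $J$ is a spin factor by
parity, and Theorem~\ref{thm:spin} applies.
\end{proof}

\section{The classification}\label{sec:classification}

In this section $\C$ is semisimple. We look for a grading to which
Theorem~\ref{thm:graded} applies.

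\subsection{De-equivariantization}

\begin{lemma}\label{lem:deequiv}
Let $X\in\C$. There is a commutative algebra $A\in\C^{\mathrm{ind}}$ such that
the direct summands of the modules $A\otimes Y$, $Y\in\C$, form a semisimple
symmetric tensor category $\C'$ with the following properties.
\begin{enumerate}
\item Every purely even or purely odd subobject of $X$ in $\C'$ is constant.
\item Semiprime algebras in $\C$ remain semiprime in $\C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\C_0$ be the tensor subcategory generated by the largest purely even
subobject of $X\oplus(X\otimes\odd)$. Its objects are purely even, so it is
Tannakian by \cite[Th\'eor\`eme~7.1]{De90}. Thus $\C_0\simeq\Rep(\Gamma)$ for
a reductive algebraic group $\Gamma$. Let $A=\mathcal O(\Gamma)$. Objects of
$\C_0$ become constant in $\C'$.

For $Y\in\C$, let $E$ be the largest subobject of $\uEnd(Y)$ lying in $\C_0$.
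It is a subalgebra on which the trace form is nondegenerate, and its
underlying vector space is $\End_{\C'}(Y)$. The radical of this
finite-dimensional algebra is $\Gamma$-stable, so it is a nilpotent ideal of
$E$. The trace vanishes on nilpotent subobjects of $\uEnd(Y)$
\cite[Lemma~4.8]{ACEOPS}, so the radical is zero. Hence $\C'$ is semisimple.

The group $\Gamma(\Bbbk)$ acts on $\C'$ by symmetric tensor autoequivalences.
A $\Gamma$-stable subobject of $Y$ comes from $\C$, because the reductive
group $\Gamma$ has a fixed point on the affine space of projections onto it.
Applying this to the largest purely even and purely odd subobjects of $X$
proves (a). Applying it to the largest nilpotent ideal of an algebra proves
(b).
\end{proof}

\subsection{The choice of a grading}

\begin{lemma}\label{lem:vertex}
Let $\g\in\C$ be absolutely simple and strongly semisimple. Assume that
$\Hom_\C(\one,\g)\neq0$ and that all purely odd subobjects of $\g$ are
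constant. Then $\g$ has a nontrivial inner $\mathbb Z$-grading whose top
component is not purely odd.
\end{lemma}

\begin{proof}
The automorphisms of $\g$ in $\C$ form an algebraic group $H$. All derivations
of $\g$ are inner \cite[Theorem~4.12]{ACEOPS}, so
$\operatorname{Lie}H=\Hom_\C(\one,\g)$. The Killing form of $\g$ is
nondegenerate on this space, because $\C$ is semisimple. If $x$ is tangent to
the unipotent radical and $y\in\operatorname{Lie}H$, then $\ad x\ad y$ is
nilpotent, so $(x,y)=0$. Hence $H$ is reductive, of positive dimension.

Choose a maximal torus of $H$, with Lie algebra $\ft$, and let
$\g=\bigoplus\g_\lambda$ be the weight decomposition. Then
$\Hom_\C(\one,\g_0)=\ft$. We identify $\ft$ with $\ft^*$ by the Killing form
of $\g$. Every root $\alpha$ of $H$ satisfies $(\alpha,\alpha)\neq0$. By a
\emph{vertex} we mean a vertex of the convex hull of the weights of $\g$. For
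each vertex $\lambda$, a generic cocharacter maximized at $\lambda$ defines a
grading with degree zero part $\g_0$ and top component $\g_\lambda$.

Suppose that $\g_\lambda$ is purely odd for every vertex $\lambda$. Then
$\uEnd(\g_\lambda)$ is a sum of copies of $\one$, so $\g_0$ acts on
$\g_\lambda$ through $\ft$, that is, by scalars. Since $\g_0$ generates
$\uEnd(\g_\lambda)$, the object $\g_\lambda$ is spanned by one odd element
$v_\lambda$. The bracket $[v_\lambda,v_{-\lambda}]$ is a non-zero multiple of
$\lambda$. From $[v_\lambda,v_\lambda]=0$ we get $(\ad v_\lambda)^2=0$, and
hence $(\lambda,\lambda)=0$. If $\mu$ is a vertex with $(\lambda,\mu)\neq0$,
then one of $[v_{\pm\lambda},v_\mu]$ is non-zero. Thus
\begin{equation}\label{eq:root}
(\lambda,\mu)\neq0\quad\Longrightarrow\quad
\mu+\lambda\ \text{ or }\ \mu-\lambda\ \text{ is a root of }H.
\end{equation}
The vertices span $\ft^*$, so $H$ has a root.

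Let $\alpha$ be any root, and choose a vertex $\lambda$ maximizing
$j=\langle\lambda,\alpha^\vee\rangle$. Then $j\geq2$, since $\alpha$ is a
weight. The reflection $\mu=\lambda-j\alpha$ is also a vertex, and
$(\lambda,\mu)=-j^2(\alpha,\alpha)/2\neq0$. As $j\alpha$ is not a root,
\eqref{eq:root} shows that $\beta=\lambda+\mu$ is a root. It satisfies
\[
(\beta,\beta)=-j^2(\alpha,\alpha).
\]
Iterating, we obtain roots with infinitely many different lengths, which is
absurd.
\end{proof}

\subsection{The main theorem}

\begin{theorem}[Killing--Cartan theorem]\label{thm:main}
Let $\C$ be a semisimple symmetric tensor category of characteristic zero. Let
$\g\in\C$ be an absolutely simple, strongly semisimple Lie algebra such that
the $\g$-module $\g\otimes\g$ is completely reducible. If $\g$ is isotropic,
then it is a twisted form of $\fsl(X)$, of $\fso(X)$, or of one of $G_2$,
$F_4$, $E_6$, $E_7$, $E_8$, $G(3)$, $F(4)$.
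\end{theorem}

\begin{proof}
Let $M$ be the image of $U(\g)$ in $\uEnd(\g\otimes\g)$. It is semiprime,
since it has a faithful completely reducible module. Apply
Lemma~\ref{lem:deequiv} with $X=\g$. A commutative algebra in
$(\C')^{\mathrm{ind}}$ is an $A$-algebra in $\C^{\mathrm{ind}}$, so it
suffices to prove that $\g$ is standard in $\C'$.

In $\C'$, the algebra $M$ is still semiprime, and $\g$ satisfies the
hypotheses of Lemma~\ref{lem:vertex}. We obtain an inner grading whose top
component $B$ is not purely odd. By Lemma~\ref{lem:theta-nonzero},
$\theta\neq0$.

The projection $\epsilon$ of $\g\otimes\g$ onto $B\otimes B$ is a polynomial
in the grading element, so it lies in $M$. By the PBW decomposition,
$\epsilon M\epsilon$ is the image of $U(\g_0)$ in $\uEnd(B\otimes B)$. If $I$
is a nilpotent ideal of $\epsilon M\epsilon$, then $MIM$ is a nilpotent ideal
of $M$, so $I=0$. Thus \eqref{eq:assumption} holds, and the result follows
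from Theorem~\ref{thm:graded}.
\end{proof}

\begin{corollary}\label{cor:main}
Let $\g$ be a central, strongly semisimple, linearly reductive Lie algebra in
a symmetric tensor category of characteristic zero. Then $\g$ is invariantless
or standard. In particular, $\g$ is standard if it has a nontrivial
$\mathbb Z$-grading, for example if it is contragredient with non-zero
generating module.
\end{corollary}

\begin{proof}
Linear reductivity forces $\C$ to be semisimple \cite[Remark~5.3]{ACEOPS}, and
$\g$ is absolutely simple by Lemma~\ref{lem:burnside}. If $\g$ is not
invariantless, then it is isotropic, and Theorem~\ref{thm:main} applies. The
derivation defined by a nontrivial grading is inner, so it gives a non-zero
morphism $\one\to\g$.
\end{proof}

\begin{remark}
The classical families do occur beyond moderate growth. For example, let $Y$
be the generating object of $\Rep(GL_t)$, with $t$ transcendental over
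$\mathbb Q$. Interpolation from $\fsl_n$ shows that $\fsl(\one\oplus Y)$
satisfies the hypotheses of Theorem~\ref{thm:main}. In contrast, the
exceptional algebras in the theorem become constant after base change, so they
generate categories of moderate growth.
\end{remark}

A central, strongly semisimple, linearly reductive Lie algebra that is not
standard would have no non-zero purely even subobject, by
Theorem~\ref{thm:main}. By Corollary~\ref{cor:cartan-powers}, its Cartan
powers $Y_n(c)$ would vanish for every $c\neq0$ and large $n$. We do not know
whether this can happen.

\begin{question}\label{q:anisotropic}
Does Theorem~\ref{thm:main} hold without the assumption that $\g$ is
isotropic?
\end{question}

\end{document}
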